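\documentclass{article}

\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\renewenvironment{proof}[1][Proof]{\par\noindent\textbf{#1. }}{ $\blacksquare$\par\bigskip}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}

\title{Soliton resolution without symmetry conditions\\ for nonlinear wave equations with zero mass}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove the soliton resolution conjecture for the equation $u_{tt}-\triangle u=f(u)$ in $\R^3$, when $f$ vanishes near zero and grows at most cubically. Every global solution which is bounded in the energy space, and whose data decay at least like a Coulomb field, splits at all large times into a free wave, finitely many travelling solitons and an error which tends to zero in the energy norm. We assume no symmetry, no sign of $f$, no bound on the number of solitons and no nondegeneracy.\bigskip

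\noindent \textbf{MSC (2020):} Primary 35L71; Secondary 35B40, 35C08, 35B60\smallskip

\noindent \textbf{Keywords:} Nonlinear wave equation, soliton resolution, zero mass, double power growth, nonradiative solutions
\end{abstract}

\section{Introduction and main results}

This paper concerns the long time behaviour of the solutions of
\begin{equation}
\Box u:=u_{tt}-\triangle u=f(u)\quad \textrm{in }[0,+\infty)\times\R^3, \label{Eq}
\end{equation}
where $f\in C^2(\R)$ is subject to one condition at zero and an unrelated one at infinity:

\begin{itemize}
\item[$(\mathbf{f}_1)$] $\exists\eta>0$ such that $f(s)=0$ for $|s|\le\eta$;

\item[$(\mathbf{f}_2)$] $\exists M>0$ such that $|f(s)|\le M|s|^3$ for all $s\in\R$.
\end{itemize}

\noindent We write $F(s):=\int_0^sf$, $\vec u:=(u,u_t)$ and $\cH:=D^{1,2}(\R^3)\times L^2(\R^3)$, with norm $\|\cdot\|$ and inner product $\langle\cdot,\cdot\rangle$. A \emph{free wave} is a solution of $\Box v=0$ with data in $\cH$. We deal with solutions $u\in C^2([0,+\infty)\times\R^3)$ of Eq.~(\ref{Eq}) such that:

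\begin{itemize}
\item[$(\mathbf{u}_1)$] $\sup_{t\ge0}\|\vec u(t)\|<+\infty$;

\item[$(\mathbf{u}_2)$] $u(0,x)=O(|x|^{-1})$ and $|\nabla u(0,x)|+|u_t(0,x)|=O(|x|^{-2})$ as $|x|\to\infty$.
\end{itemize}

\noindent A \emph{soliton} of velocity $\nu\in\R^3$, $|\nu|<1$, is a nonzero $Q\in D^{1,2}(\R^3)$ such that $Q(x-\nu t)$ solves the equation. We then set $\vec Q:=(Q,-\nu\cdot\nabla Q)$. Solitons are the Lorentz transforms of the solutions of $-\triangle Q=f(Q)$, which is a scalar field equation with \emph{zero mass} in the sense of \cite{BL1,BL2} (see \cite{CW,Med} for recent results).

The \emph{soliton resolution conjecture} predicts that a bounded solution of a nonlinear dispersive equation eventually becomes a sum of solitons and radiation (see \cite{KK,Sof,Tao09}). Among non-integrable conservative equations, it is best understood for the energy-critical wave equation, for which we recall two results.

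\begin{theorem}[\cite{DKM13}]\label{THM:DKM}
Every global radial finite energy solution of $\Box u=u^5$ in $\R^3$ is, as $t\to+\infty$, the sum of a free wave, finitely many decoupled dilations of stationary solutions and an error which tends to zero in $\cH$.
\end{theorem}

\begin{theorem}[\cite{DJKM}]\label{THM:DJKM}
For every global solution of $\Box u=u^5$ in $\R^3$ satisfying $(\mathbf{u}_1)$, there exists a sequence $t_n\to+\infty$ along which $\vec u(t_n)$ is the sum of a free wave, finitely many decoupled translations and dilations of solitons and an error which tends to zero in $\cH$.
\end{theorem}

Theorem \ref{THM:DKM}, extended to higher dimensions in \cite{DKM23,JL}, holds at all large times, but the symmetry keeps the solitons at the origin. Theorem \ref{THM:DJKM} lets them move, but it only describes one sequence of times. Other results concern radial waves in a trapping potential \cite{JLX}, a single particle coupled to a linear field \cite{KS}, or damped equations \cite{CMY}. For Schr\"odinger equations in high dimensions, Tao \cite{Tao07} obtained a decomposition at all large times and without symmetry, in which the localized pieces are not known to be solitons.

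Our main result removes both restrictions of Theorems \ref{THM:DKM} and \ref{THM:DJKM} for Eq.~(\ref{Eq}). To our knowledge, no resolution of this kind was known for a non-integrable, Poincar\'e invariant wave equation which has solitons.

\begin{theorem}\label{THM:main}
Assume $(\mathbf{f}_1)$, $(\mathbf{f}_2)$ and let $u$ be a solution of Eq.~(\ref{Eq}) satisfying $(\mathbf{u}_1)$, $(\mathbf{u}_2)$. Then there exist a free wave $v$ and a finite subset $\cV$ of the open unit ball such that every sequence $t_n\to+\infty$ has a subsequence along which
\[
\Big\|\vec u(t_n)-\vec v(t_n)-\sum_{j=1}^m\vec Q_j(\cdot-x_n^j)\Big\|\to0 .
\]
Here $m\ge0$, each $Q_j$ is a soliton of velocity $\nu_j\in\cV$, $x_n^j/t_n\to\nu_j$, and $|x_n^i-x_n^j|\to\infty$ for $i\ne j$.
\end{theorem}

Since the sequence $t_n$ is arbitrary, an argument by contradiction gives at once the following statement in continuous time.

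\begin{corollary}
Under the same assumptions, for every $\eps>0$ and every sufficiently large $t$ there are finitely many solitons $Q_j$, with velocities in $\cV$, such that $\|\vec u(t)-\vec v(t)-\sum_j\vec Q_j\|<\eps$ and the sets $\{|Q_j|\ge\eta\}$ are at mutual distances larger than $1/\eps$.
\end{corollary}

Our starting point is the idea of Guida and Rolando \cite{GR} (see also \cite{BPR}). In a stationary problem, they showed that a double power condition $|f(s)|\le M\min\{|s|^{q_1-1},|s|^{q_2-1}\}$ can give compactness at small and at large scales when no single power does, because the solution may then be estimated in a sum $L^{q_1}+L^{q_2}$. Eq.~(\ref{Eq}) presents the same conflict: the only single power admitting solitons is the fifth, and with it compactness is lost through dilations. Conditions $(\mathbf{f}_1)$, $(\mathbf{f}_2)$ correspond to $q_1=4$ and $q_2=\infty$, a choice which keeps the solitons and removes the dilations. The splitting in $L^4+L^\infty$, performed on light cones, gives our basic estimate (Lemma \ref{LEM:cone}).

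In Section \ref{SEC:profiles} we obtain the decomposition with nonradiative solutions in place of solitons, by means of a double Duhamel argument in the spirit of \cite{Tao07}. In Section \ref{SEC:vel} we exclude collisions at positive relative speed for large times, adapting the convex weights of many-body scattering theory \cite{Der,Graf}. In Section \ref{SEC:proof} we prove that the nonradiative limits are solitons. The strategy of classifying nonradiative solutions comes from \cite{DKM13,DKM23}. Here we carry it out by studying multipole moments, with an argument reminiscent of Tur\'an's power sum method \cite{Tur}, and we never linearize around a soliton.

\begin{remark}\quad
\begin{enumerate}
\item The solitons in Theorem \ref{THM:main} are allowed to depend on the sequence $t_n$. We do not prove that their shapes converge as $t\to+\infty$.

\item Condition $(\mathbf{f}_2)$ can be dropped if $u$ is known to be bounded, since $f$ may be modified outside the range of $u$.

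\item Condition $(\mathbf{f}_1)$ is essential to our proof, which needs moments of every order. We make no claim for a finite exponent $q_2$, nor for $f(u)=u^5$.
\end{enumerate}
\end{remark}

\begin{example}
A model case is $f(s)=(|s|-1)_+^3\sgn s$. For this function, as for every odd $f$ satisfying $(\mathbf{f}_1)$, $(\mathbf{f}_2)$ whose primitive is somewhere positive, there are infinitely many stationary solutions \cite{BL1,BL2}, and hence infinitely many solitons of each velocity.
\end{example}

\section{Existence of limit profiles\label{SEC:profiles}}

From now on the hypotheses of Theorem \ref{THM:main} are in force and, after dividing $u$ by $\eta$, we assume $\eta=1$. Points of $\R^4$ are denoted by $X=(t,x)$, and $C,c,J$ are positive constants depending on $f$ and $u$. We pass to subsequences without relabelling.

We shall use the following standard facts. For every sphere or plane $S\subset\R^3$,
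\begin{equation}
\int_Sw^4\le C\|\nabla w\|_{L^2}^4\qquad\textrm{for all }w\in D^{1,2}(\R^3). \label{trace}
\end{equation}
Every free wave tends to zero in $L^6$ as $t\to+\infty$, and the images of its energy and momentum densities under $x\mapsto x/t$ converge to measures carried by the unit sphere \cite{Fri}. Since $f(u)\in L^\infty_tL^2_x$, the map $t\mapsto\vec u(t)\in\cH$ is continuous. If $u_L$ is the free wave with the same data as $u$, then $(\mathbf{u}_2)$ and Kirchhoff's formula give
\begin{equation}
|u_L(t,x)|\le C\frac{\log(2+t+|x|)}{1+t+|x|}\le C(1+t)^{-3/4}. \label{uL}
\end{equation}
Finally, the energy-momentum tensor
\[
T:=Du\otimes Du+\Lambda\,\mathrm{diag}(-1,1,1,1),\quad Du:=(u_t,-\nabla u),\quad \Lambda:=\frac{u_t^2-|\nabla u|^2}{2}+F(u),
\]
is symmetric, divergence free in $(t,x)$ and bounded in $L_t^\infty L_x^1$. Its first row $(e,p)$ consists of the densities of energy and momentum. For $\omega\in S^2$ and $N=(1,-\omega)$ we have
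\begin{equation}
T(N,N)=(u_t+\omega\cdot\nabla u)^2, \label{null}
\end{equation}
whatever the sign of $F$.

\begin{lemma}\label{LEM:light}
For every $\eps>0$ there exist $A>1$ and $\delta>0$ with the following property. If $U$ is a distributional solution of $\Box U=f(U)$ for $|t|<A$, with $\|\vec U(t)\|\le\sup\|\vec u\|$ and $\|U(0)\|_{L^2(B_2)}\ge\eps$, then
\[
\int_{|X|<A}(U_t+\omega\cdot\nabla U)^2\,dX\ge\delta\qquad\textrm{for all }\omega\in S^2 .
\]
\end{lemma}

\begin{proof}
Otherwise we can pass to the limit in $C_{\rm loc}(\R;L^4_{\rm loc})$ and find an entire solution $\varphi(x-t\omega)$ with $0\ne\varphi\in D^{1,2}$. Take $\omega=(0,0,1)$. By (\ref{trace}) and density, the map $x_3\mapsto\varphi(\cdot,x_3)\in L^4(\R^2)$ is continuous and tends to zero at infinity. Every slice $\psi=\varphi(\cdot,x_3)$ solves $-\triangle\psi=f(\psi)$ in $\R^2$, so that $\|\psi\|_{L^\infty}\le C(\|\psi\|_{L^4}+\|\psi\|_{L^4}^3)$ by elliptic estimates. Hence a slice with small $L^4$ norm is harmonic, and therefore zero. By continuity all the slices vanish, a contradiction.
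\end{proof}

We call \emph{conic annulus} any set
\[
\Gamma=\{X_0+(\pm|y|,y):R\le|y|\le2R\}\cap\{t\ge0\},\qquad X_0\in\R^4,\ R\ge1,
\]
with a fixed sign, endowed with the measure $dy$. Set $\cK_\eps:=\{(t,x):\|u(t)\|_{L^2(B_2(x))}\ge\eps\}$.

\begin{lemma}\label{LEM:cone}
(i) The points of $\cK_\eps$ within distance $1$ of a conic annulus, or of a null hyperplane, can be covered by a number of unit balls which only depends on $\eps$.

(ii) $\int_\Gamma|f(u)|\,dy\le C$ for every conic annulus $\Gamma$.
\end{lemma}

\begin{proof}
Let $\tilde u(y):=u(X_0+(\pm|y|,y))$ and $r=|y|$. The vector field $T\,(t-t_0,x_0-x)$ has divergence $T^{00}-\sum_iT^{ii}$, which is bounded in $L^\infty_tL^1_x$. By (\ref{null}), its flux density through the cone is $r(\partial_r\tilde u)^2$, up to the sign. The divergence theorem in the solid cone, between the two times which bound $\Gamma$, gives
\begin{equation}
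\int_\Gamma(\partial_r\tilde u)^2dy\le C. \label{flux}
\end{equation}

(i) Take $A,\delta$ from Lemma \ref{LEM:light}. We may assume $R\ge10A$ and disregard the set $\cK_\eps\cap\{t\le A\}$, which is bounded because $u([0,A])$ is compact in $L^6$. Consider $k$ of the remaining points at mutual distances larger than $2A$. On the ball of radius $A$ around each of them, the radial direction is constant up to $O(A/R)$. These balls are covered by the time translates of the cone by $O(A)$, with $R/2\le r\le4R$. Lemma \ref{LEM:light}, (\ref{flux}) and $(\mathbf{u}_1)$ give $k\delta\le CA+CR(A/R)^2$, so that $k$ is bounded. Null hyperplanes are local limits of conic annuli, and the same bound follows for them.

(ii) We split $u$ into its truncation at the levels $\pm1/2$ and a remainder of modulus $g:=(|u|-1/2)_+$. By $(\mathbf{f}_1)$ and $(\mathbf{f}_2)$,
\[
|f(u)|+|F(u)|\le Cg^4 .
\]
Let $S_r$ be the sphere of radius $r$ in $\Gamma$. By (\ref{trace}) we may assume $R\ge2$. If $S_r$ does not meet $\cK_\eps$, the trace theorem gives $\int_\Sigma u^2\le C\eps$ on every unit cap $\Sigma\subset S_r$. For small $\eps$, then, $g$ vanishes on half of $\Sigma$, and the Poincar\'e and Ladyzhenskaya inequalities yield
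\[
\int_\Sigma g^4\le C\int_\Sigma g^2\int_\Sigma|\nabla_{S_r}g|^2\le C\eps\int_\Sigma|\nabla\tilde u|^2 .
\]
By (i), the other radii form a set of measure at most $C_\eps$, and there we use (\ref{trace}). Hence $\int_\Gamma g^4\le C_\eps+C\eps\int_\Gamma|\nabla\tilde u|^2$. The energy identity gives $\int_\Gamma(\frac12|\nabla\tilde u|^2-F(\tilde u))\le C$. Fixing $\eps$ small, we conclude that $\int_\Gamma g^4\le C$.
\end{proof}

Extend $f(u)$ by zero for $t<0$, and denote the advanced and retarded potentials by
\[
\Phi^\pm[H](t,x):=\frac1{4\pi}\int_{\R^3}H(t\pm|y|,x+y)\frac{dy}{|y|}.
\]
By (\ref{trace}) and Lemma \ref{LEM:cone}(ii), for $H=|f(u)|$ and $\rho\le1\le R$,
\begin{equation}
\textrm{the regions $|y|\le\rho$ and $|y|\ge R$ contribute at most $C\rho^{1/2}$ and $C/R$.} \label{tails}
\end{equation}

\begin{lemma}\label{LEM:duh}
The function $u$ is bounded and uniformly continuous. There exists a free wave $v$, tending to zero uniformly as $t\to+\infty$, such that
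\begin{equation}
u=u_L+\Phi^-[f(u)]=v+\Phi^+[f(u)] \label{duh}
\end{equation}
and $\langle\vec u(t)-\vec v(t),\vec z(t)\rangle\to0$ as $t\to+\infty$ for every free wave $z$.
\end{lemma}

\begin{proof}
The first identity is Duhamel's formula, so $u$ is bounded by (\ref{uL}) and (\ref{tails}). A space-time translation by $h$ changes $u(t)$ by $O(|h|)$ in $L^2(\R^3)$, and hence by $O(|h|^{1/2})$ in $L^2$ of any sphere with radius in $[\rho,R]$. Together with (\ref{tails}), this shows that $\Phi^\pm[f(u)]$ are uniformly continuous. So are $u$ and $v:=u-\Phi^+[f(u)]$.

For $t\le\tau$, the free wave with data $\vec u(\tau)$ at time $\tau$ equals $u-\Phi^+[f(u)1_{t\le\tau}]$. These waves are bounded in $\cH$ and converge to $v$ locally uniformly as $\tau\to+\infty$. Thus $v$ is a free wave and their data converge weakly to $\vec v(0)$, which is the last claim. Finally, $v$ tends to zero in $L^6$, and so uniformly.
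\end{proof}

We call $\cK:=\{|u|\ge1/2\}$ the \emph{core} of $u$. By uniform continuity, $\cK\subset\cK_\eps$ for some $\eps$. Using also the $L^6$ bound, the part of $\cK$ in any unit time interval is covered by $J$ unit balls. By (\ref{uL}) and (\ref{tails}),
\begin{equation}
|u(X)|\le C(1+t)^{-3/4}+C/\dist(X,\cK). \label{decay}
\end{equation}

\begin{lemma}\label{LEM:tracks}
There exist $\ell\in(0,1)$ and $t_*>0$ such that every point of $\cK\cap\{t\ge t_*\}$ lies on a polygonal curve $x(t)$, $t\ge t_*$, with vertices in $\cK$ and edges of length at most $C$, satisfying
\[
|x(t)-x(t')|\le\ell|t-t'|+C .
\]
In particular $\cK\subset\{|x|\le\ell t+C\}$.
\end{lemma}

\begin{proof}
Take $t_*$ such that $|u_L|,|v|\le1/4$ for $t\ge t_*$. By (\ref{duh}) and (\ref{tails}), there are $\rho,R>0$ such that each of the two light cones of a point of $\cK\cap\{t\ge t_*\}$ meets $\cK$ at some radius in $[\rho,R]$. Iterating in both directions, we obtain points $(t_i,x_i)\in\cK$ with $|x_{i+1}-x_i|=t_{i+1}-t_i\in[\rho,R]$.

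For every $\omega\in S^2$ the sequence $t_i-\omega\cdot x_i$ is nondecreasing, and by Lemma \ref{LEM:cone}(i) it has at most $C$ terms in any unit interval. Hence, for $i<k$,
\[
t_k-t_i-|x_k-x_i|\ge c(k-i)-1\ge c(t_k-t_i)/R-1 .
\]
The last claim follows because $\cK\cap\{t\le t_*\}$ is bounded.
\end{proof}

We call these curves \emph{tracks}. For each $t\ge t_*$ there is a set $Z(t)\subset\R^3$ of at most $J$ points, lying on tracks, such that at time $t$ every track is within distance $C$ of $Z(t)$.

A \emph{limit profile} is a locally uniform limit $U$ of $u(X_n+\cdot)$, where $X_n=(t_n,x_n)$ and $t_n\to+\infty$. It is a bounded entire solution, which is bounded in $\cH$ and satisfies the usual conservation laws. Set $K_U:=\{|U|\ge1\}$. Passing to the limit in (\ref{duh}) by means of (\ref{tails}), and in Lemma \ref{LEM:tracks}, we get
\begin{equation}
U=\Phi^-[f(U)]=\Phi^+[f(U)],\qquad K_U\subset\{|x|\le\ell|t|+C_U\}. \label{nonrad}
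\end{equation}
The covering property of Lemma \ref{LEM:cone}(i) also passes to $K_U$.

\begin{lemma}\label{LEM:profile}
For every limit profile $U$, the integral $\int_{\R^3}f(U(s+\omega\cdot x,x))\,dx$, where $\omega\in S^2$, does not depend on $s$. There exists $c_0>0$ such that every nonzero limit profile has energy at least $c_0$.
\end{lemma}

\begin{proof}
Call the integral $G(s,\omega)$; it is bounded and continuous. By (\ref{nonrad}) and Fubini's theorem, $\int f(U)\psi\,dX=0$ whenever $\psi=\Phi^+[k]-\Phi^-[k]$ with $k\in C_c^\infty(\R^4)$, that is, for every free wave $\psi$ with data in $C_c^\infty$. If $P$ is a homogeneous polynomial of degree $l$ and $g\in C_c^\infty(\R)$, one such wave is
\[
\int_{S^2}P(\omega)g^{(l+1)}(t-\omega\cdot x)\,d\omega=2\pi P(-\nabla)\frac{g(t+|x|)-g(t-|x|)}{|x|}.
\]
Hence $\int G(s,\omega)P(\omega)\,d\omega$ is a polynomial in $s$. Being bounded, it is constant, and the first claim follows.

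If $U\ne0$, then $K_U\ne\varnothing$ by (\ref{nonrad}), and we may assume $0\in K_U$. Take $A,\delta$ from Lemma \ref{LEM:light}, and a smooth nondecreasing $g$ with $g=0$ near $-\infty$, $g=1$ near $+\infty$ and $g'>0$ on $[-2A,2A]$. By (\ref{null}), the densities of $U$ satisfy
\[
\frac d{dt}\int g(t-\omega\cdot x)(e-\omega\cdot p)\,dx=\int g'(t-\omega\cdot x)(U_t+\omega\cdot\nabla U)^2dx .
\]
Outside $K_U$ we have $e-\omega\cdot p\ge0$. On $K_U$ the weight $g$ equals $1$ for large $t$ and $0$ for large $-t$. Integrating in time, we get $\int(e-\omega\cdot p)\,dx\ge c\delta$. It remains to add the inequalities for $\omega$ and $-\omega$.
\end{proof}

Given $t_n\to+\infty$, we can choose, along a subsequence, points $x_n^1,\dots,x_n^m\in Z(t_n)$ with diverging mutual distances, such that $Z(t_n)$ stays at bounded distance from them and $u(t_n+\cdot,x_n^j+\cdot)$ converges to a limit profile $U^j\ne0$.

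\begin{lemma}\label{LEM:strong}
With this notation, $\big\|\vec u(t_n)-\vec v(t_n)-\sum_j\vec U^j(0,\cdot-x_n^j)\big\|\to0$.
\end{lemma}

\begin{proof}
The translates by $x_n^j$ of $\vec u(t_n)$ converge weakly to $\vec U^j(0)$, and those of $\vec v(t_n)$ and $\vec u_L(t_n)$ to zero. So it suffices to show that $\|\vec u(t_n)-\vec v(t_n)\|^2\to\sum_j\|\vec U^j(0)\|^2$.

Let $z_n$ be the free wave with data $\vec u(t_n)-\vec u_L(t_n)$ at time $t_n$. We have $\frac d{dt}\langle\vec u-\vec v,\vec z_n\rangle=\int f(u)\partial_tz_n\,dx$. Lemma \ref{LEM:duh}, applied with $z=u_L-v$ and with $z=z_n$, gives
\[
\|\vec u(t_n)-\vec v(t_n)\|^2=-\int_{t_n}^\infty\!\!\int f(u)\,\partial_tz_n\,dx\,dt+o(1).
\]
For fixed $L$, the contribution of $t_n<t<t_n+L$ converges to
\[
\sum_j\Big(\|\vec U^j(0)\|^2-\langle\vec U^j(L),\vec z^{\,j}(L)\rangle\Big),
\]
where $z^j$ is the free wave with data $\vec U^j(0)$. The last inner products tend to zero as $L\to\infty$, by (\ref{nonrad}) and the argument of Lemma \ref{LEM:duh}. It remains to prove that
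\begin{equation}
\int_{t_n+L_n}^\infty\int f(u)\,\partial_tz_n\,dx\,dt\to0\qquad\textrm{whenever }L_n\to\infty. \label{far}
\end{equation}

Take a smooth partition of unity of $\R^4$ made of lattice translates of one function, whose supports (\emph{cells}) have diameter less than $1/2$. Consider a cell containing a point $X=(t_n+\tau,x)\in\cK$ with $\tau\ge L_n$. On this cell $z_n=\Phi^-[f(u)1_{t\le t_n}]$. This only involves points $X'=(t',x')\in\cK$ with $t'\le t_n$, lying within distance $1$ of the backward cone of $X$.

Since $\cK\subset\{|x|\le\ell t+C\}$, such points satisfy $t'\ge ct_n-C$. Put $r:=t_n+\tau-t'\ge\tau$. Following the tracks of $X$ and $X'$ to the time $t_n$, we find $i,j$ such that
\[
\big|\,r-|x_n^i-x_n^j|\,\big|\le\ell r+C .
\]
So $r$ lies in a bounded number of dyadic intervals, and by Lemma \ref{LEM:cone} the points $X'$ are covered by a bounded number of unit balls. Let $d(\tau)$ be the least of the distances $|x_n^i-x_n^j|$ which exceed $(1-\ell)\tau/2$, with $d(\tau)=\infty$ if there is none. Then $r\ge d(\tau)/2$, and
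\begin{equation}
|z_n|\le\frac C{d(\tau)}\le\frac C\tau\quad\textrm{on the cell},\qquad\sum_{\rm cells}\frac1{d(\tau)}\le C . \label{cells}
\end{equation}

Call a cell \emph{exceptional} if it meets $\{t=t_n+L_n\}$, or if it lies within distance $L_n^{1/2}$ of the forward cone of some $(t_n,x_n^j)$. By Lemma \ref{LEM:cone}(i), there are at most $CL_n^{1/2}$ such cells in each dyadic range of $\tau$. Since $\partial_tf(u)$ is bounded in $L_t^\infty L_x^2$, an integration by parts and (\ref{cells}) show that they contribute $O(L_n^{-1/2})$ to (\ref{far}). Any other cell contributes at most $C$ times the oscillation of $z_n$ on it. By (\ref{cells}), it is enough to show that this oscillation is $o(1/d(\tau))$, uniformly.

Take any sequence of non-exceptional cells. Along a subsequence, the corresponding points $X'$ stay at bounded distance from finitely many mutually diverging points $X_n^k=(t_n^k,y_n^k)$, whose values of $r$ we call $r_n^k$. We have $t_n^k\to\infty$, and also $t_n-t_n^k\to\infty$, because the cells are not exceptional. Seen from $X_n^k$, the function $u$ converges to a limit profile $U$, and the backward cones of the points of the cell converge to parallel null hyperplanes. Therefore the contribution of this group to $4\pi r_n^kz_n$ converges, uniformly on the cell, to the integral of $f(U)$ over these hyperplanes. That integral is constant by Lemma \ref{LEM:profile}, and (\ref{far}) follows.
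\end{proof}

\section{Existence of asymptotic velocities\label{SEC:vel}}

If $\cK$ is bounded, Lemma \ref{LEM:strong} already gives Theorem \ref{THM:main} with $m=0$. So we assume that it is not, and we look at the tracks from far away.

Fix $\ell'\in(\ell,1)$ and $\chi_0\in C_c^\infty(B_1)$ equal to $1$ on $B_{\ell'}$, and set $T^\flat:=\chi_0(x/t)T$. By Lemma \ref{LEM:strong},
\begin{equation}
T^\flat(t_n)=\sum_jT[U^j](0,\cdot-x_n^j)+o(1)\quad\textrm{in }L^1(\R^3), \label{Tflat}
\end{equation}
where $T[U^j]$ is the tensor of $U^j$, while $T-T^\flat$ is the tensor of the free wave $v$ up to $o(1)$ in $L^1$. Hence the energy and momentum of $T^\flat$ have limits as $t\to+\infty$, and $\|\mathrm{div}\,T^\flat(t)\|_{L^1}=o(1/t)$.

Given $X_n=(t_n,x_n)$ and $\lambda_n\to\infty$, a subsequence of $\lambda_n^3T^\flat(X_n+\lambda_n\cdot)$ converges to a symmetric, divergence free measure $T_t\,dt$. By the conservation laws, the first row converges weakly to measures $(e_t,p_t)$, locally uniformly in $t$. We speak of an \emph{outer limit} if $X_n=0$ (it is defined for $t>0$), and of an \emph{inner limit} if $\lambda_n=o(t_n)$ (it is defined for $t\in\R$). By a diagonal argument, each of the two classes is sequentially compact and invariant under dilations.

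\begin{lemma}\label{LEM:dust}
In an inner or outer limit, each $e_t$ is a sum of at most $J$ atoms of mass at least $c_0$. The atoms are exactly the limit points of the rescaled cores, and each of them lies on an $\ell$-Lipschitz curve of atoms defined for all times. For almost every $t$ one has $T_t=(1,b)\otimes(1,b)\,e_t$, where $b$ is the velocity of these curves.
\end{lemma}

\begin{proof}
The first two statements follow from (\ref{Tflat}) and Lemmas \ref{LEM:tracks} and \ref{LEM:profile}, which also show that $T_t$ is carried by the atoms. The curves chosen through the atoms at rational times form a countable family which covers all the atoms.

Let $y(t)$ be one of the curves. Test $\mathrm{div}\,T=0$ with $\varphi(t)(x_i-y_i(t))\chi_0((x-y(t))/\eps)$ and let $\eps\to0$. We obtain $T_t^{i\alpha}(\{y(t)\})=\dot y_i(t)\,T_t^{0\alpha}(\{y(t)\})$ for $\alpha=0,\dots,3$ and almost every $t$. The symmetry of $T_t$ gives the formula.
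\end{proof}

A nonzero limit has constant energy $E$ and momentum $P$. Set $\bar b:=P/E$ and $I(t):=\int|x-\bar bt|^2de_t$. Then
\[
I'=2\int(x-\bar bt)\cdot(b-\bar b)\,de_t,\qquad I''=2\int|b-\bar b|^2de_t .
\]
So $\sqrt I$ is convex, and $I(t)/t^2$ has finite limits $\sigma_\pm$ as $t\to\pm\infty$ (only $\sigma_+$ in the outer case). If $I(0^+)=0$, then $\sigma_+\ge I(1)$. If $\sigma_+=\sigma_-=0$, then $I$ is constant and all the atoms move with velocity $\bar b$; we call such an inner limit \emph{parallel}.

A limit is a \emph{forward} (\emph{backward}) \emph{star} if, for $t>0$ (for $t<0$), $e_t$ is the image of a fixed measure $\mu$ under $y\mapsto ty$. Its \emph{variance} is $\Var\mu:=\int|y-\bar b|^2d\mu$. If $I(t)$ is a multiple of $t^2$ on one of these half-lines, then $\int|x-bt|^2de_t=I-tI'+t^2I''/2=0$, and the limit is a star. Thus large dilations of any limit produce stars with the same energy and with variances $\sigma_\pm$.

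Suppose now that $(X_n,\lambda_n)$ generates a nonzero forward star $\mu$. Put $\tau=t-t_n$ and $y=(x-x_n)/\tau$, and let $\delta>0$ be small, depending on $\mu$. Define $\lambda_n'$ as the first $\tau\ge\lambda_n$ at which $\cK$ has a point with
\[
|y|\le6\quad\textrm{and}\quad\dist(y,\supp\mu)\ge\delta .
\]
In the inner case we replace $\lambda_n'$ by $\min\{\lambda_n',\kappa t_n\}$, where $\kappa>0$ is so small that $T^\flat=T$ for $|\tau|\le\kappa t_n$, $|y|\le6$. By Lemma \ref{LEM:dust}, $\lambda_n'/\lambda_n\to\infty$.

\begin{lemma}\label{LEM:trap}
Assume $\lambda_n'<\infty$. In any limit generated by $(X_n,\lambda_n')$, the part contained in $\{|x|\le t,\ 0<t\le1\}$ has the same energy and momentum as the star, and
\begin{equation}
\int_{|x|\le1}|x-\bar b|^2de_1\ge\Var\mu+\int_{|x|\le1}\dist(x,\supp\mu)^2de_1 . \label{trap}
\end{equation}
The same holds for backward stars, after reversing time.
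\end{lemma}

\begin{proof}
For $\lambda_n\le\tau\le\lambda_n'$, a track either satisfies $\dist(y,\supp\mu)\le\delta+o(1)$ throughout, or $|y|\ge6-o(1)$ throughout. In the second case it stays in $\{|x-x_n|\ge4\lambda_n'\}$. So the part under consideration is isolated from the rest, and it has constant energy and momentum. In the outer case these are the same for all limits. In the inner case they are the limits of the integrals of $(e,p)$ over $\{|x-x_n|\le3\lambda_n'\}$ at $\tau=\lambda_n$, which by (\ref{Tflat}) are the energy and momentum of the star.

Let $\chi=\chi(|y|)$ be smooth and nonincreasing, equal to $1$ for $|y|\le2$ and to $0$ for $|y|\ge3$. Outside $\cK$ we have $|p|\le e$, and so
\[
\frac d{d\tau}\int\chi e\,dx\ge\frac1\tau\int|\chi'|\,e\,dx .
\]
The integral $\int\chi e\,dx$ has the same limit at $\tau=\lambda_n$ and at $\tau=\lambda_n'$. Therefore
\begin{equation}
\int_{\lambda_n}^{\lambda_n'}\frac1\tau\int|\chi'|\,e\,dx\,d\tau\to0 . \label{edge}
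\end{equation}

By mollifying the maximum of the tangent planes to $|y-\bar b|^2$ at the atoms of $\mu$, we get a smooth convex function $h$ which coincides with each of these planes within distance $2\delta$ of the corresponding atom. Then $a:=\tau h(y)$ is convex in $(\tau,x)$. Define
\[
\mathcal M(\tau):=\int\chi\,(a_\tau e+\nabla a\cdot p)\,dx .
\]
The support of $\chi D^2a$ is at distance at least $c\tau$ from $\cK$. There $\Lambda=\frac14\Box(u^2)$, and $|u|\le C\tau^{-3/4}$ by (\ref{decay}). Since $D^2a(Du,Du)\ge0$,
\[
\mathcal M'(\tau)\ge-\frac14\int\chi\,\Box a\;\Box(u^2)\,dx-\frac C\tau\int|\chi'|\,e\,dx .
\]
We integrate in $\tau$ and move $\Box$ onto $\chi\Box a$, which is homogeneous of degree $-1$. The interior term is $O(\int\tau^{-3/2}d\tau)$ and the boundary terms are $O(\lambda_n^{-1/4})$. With (\ref{edge}), this gives $\mathcal M(\tau)\ge\mathcal M(\lambda_n)-o(1)$ on $[\lambda_n,\lambda_n']$.

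The contribution of $T-T^\flat$ to $\mathcal M$ is zero in the inner case and has a limit as $t\to+\infty$ in the outer case, so it cancels. The contribution of $T^\flat$ to $\mathcal M(\lambda_n)$ tends to $\int h\,d\mu=\Var\mu$. In the new limit we thus have
\[
\frac d{dt}\int_{|x|\le t}t\,h(x/t)\,de_t\ge\Var\mu\qquad\textrm{for }0<t<1,
\]
whence $\int_{|x|\le1}h\,de_1\ge\Var\mu$. This is (\ref{trap}), because $|x-\bar b|^2=h(x)+\dist(x,\supp\mu)^2$ at the atoms involved.
\end{proof}

\begin{lemma}\label{LEM:vel}
There exists a finite set $\cV\subset\overline{B_\ell}$ such that $\dist(x/t,\cV)\to0$ as $t\to+\infty$ with $(t,x)\in\cK$. For every $\eps>0$ there exist $L,t_\eps>0$ such that every track with $x(t)/t\to\nu\in\cV$ satisfies
\[
|x(t+L)-x(t)-\nu L|\le\eps L\qquad\textrm{for all }t\ge t_\eps .
\]
\end{lemma}

\begin{proof}
We argue in three steps.

\emph{Step 1: the set $\cV$.} Choose an outer star $\mu$ of maximal variance. If $\lambda_n'<\infty$ for infinitely many $n$, the new outer limit has at $t=1$ an atom at distance $\delta$ from $\supp\mu$. By (\ref{trap}) it satisfies $\sigma_+\ge I(1)\ge\Var\mu+c_0\delta^2$, against maximality. Since $\delta$ is arbitrarily small, we can take $\cV=\supp\mu$.

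\emph{Step 2: every nonzero inner limit is parallel.} Otherwise, let $E^*$ be the supremum of the energies of the non-parallel ones. Among the inner stars with energy at least $E^*-c_0/2$, choose one of maximal variance. This variance is positive, and we may assume that the star is a forward one. Consider the limit of Lemma \ref{LEM:trap}.

Its part issuing from the origin is not a single straight line, because such a line would have velocity $\bar b$ and would violate (\ref{trap}). By Step 1, this excludes that $\lambda_n'/t_n$ has a positive limit. So the new limit is inner and non-parallel, and its energy is at most $E^*$. By Lemma \ref{LEM:dust}, it has no atoms besides those issuing from the origin. As in Step 1 we get $\sigma_+\ge\Var\mu+c_0\delta^2$, a contradiction.

\emph{Step 3: the velocity.} Let $X_n$ lie on tracks with limit velocity $\nu$, and let $\lambda_n\to\infty$, $\lambda_n=o(t_n)$. We claim that the resulting parallel limit has velocity $\nu$. Its energy and momentum are those of the terms of (\ref{Tflat}) with $|x_n^j-x_n|=O(\lambda_n)$. Let $\tilde\lambda_n$ be the minimum of $t_n$ and of the remaining distances $|x_n^j-x_n|$. The limit generated by $(X_n,\tilde\lambda_n)$ has at the origin an atom with the same energy and momentum.

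If $\tilde\lambda_n/t_n$ has a positive limit, this atom moves with velocity $\nu$ by Step 1. Otherwise the new limit is parallel, has the same velocity as the old one, and contains more terms of (\ref{Tflat}). After at most $J$ repetitions, the claim follows.

If the last statement of the lemma were false, it would fail with $L=n$ at some time $t_n\ge n^2$. This contradicts the claim with $\lambda_n=n$.
\end{proof}

\section{Proof of Theorem \ref{THM:main}\label{SEC:proof}}

Fix $\nu\in\cV$ and consider the limit profiles obtained along sequences with $x_n/t_n\to\nu$. We compose them with the Lorentz transformation which maps the time axis onto the line $x=\nu t$, and we call $\Omega$ the resulting family. It is invariant under translations and sequentially compact for locally uniform convergence. We have to show that its elements do not depend on $t$. Every $U\in\Omega$ has the following properties:

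\begin{itemize}
\item[$(\mathbf{P}_1)$] $U=\Phi^-[f(U)]$, and $\int f(U)\,g'(N\cdot X)\,dX=0$ for every $g\in C_c^\infty(\R)$ and every null vector $N\ne0$;

\item[$(\mathbf{P}_2)$] the intersection of $K_U$ with any null hyperplane is covered by $J$ unit balls;

\item[$(\mathbf{P}_3)$] for every $X\in\R^4$ there is a set $Y(X)\subset\R^3$ of at most $J$ points such that
\[
\dist(x',Y(X))\le\eps|X'-X|+C_\eps\qquad\textrm{for all }X'=(t',x')\in K_U\textrm{ and }\eps>0,
\]
where $C_\eps$ does not depend on $X$.
\end{itemize}

\noindent Indeed, $(\mathbf{P}_1)$ and $(\mathbf{P}_2)$ were proved in Section \ref{SEC:profiles} and are Lorentz invariant, up to the value of $J$. Before the transformation, Lemma \ref{LEM:vel} shows that, for $(t',x')\in K_U$, the point $x'-\nu t'$ is within distance $\eps|t'-t|+C_\eps$ of a limit point of $Z(t_n+t)-x_n-\nu t$. The new space variable is a linear function of $x-\nu t$, and $(\mathbf{P}_3)$ follows. Taking $X=0$, we see that
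\begin{equation}
|x|\le\eps|t|+C_{\eps,U}\qquad\textrm{on }K_U,\textrm{ for every }\eps>0. \label{sublin}
\end{equation}

For $\omega\in S^2$, choose a positively oriented orthonormal basis $(\mathbf e_1,\mathbf e_2,\omega)$ and put $\zeta(x):=x\cdot(\mathbf e_1+i\mathbf e_2)$. Up to a factor of modulus one, $\zeta$ only depends on $\omega$. We define the \emph{moments} of a function $H$ by
\[
M_k[H](s,\omega):=\int_{\R^3}H(s+\omega\cdot x,x)\,\zeta(x)^k\,dx,\qquad k=0,1,2,\dots
\]

We shall use the following unique continuation theorem \cite{Ruiz}. Let $W\in L^2$ solve $\Box W=VW$ in a cylinder $(t_1,t_2)\times B$, where $V$ is bounded and $B$ is a ball of diameter less than $t_2-t_1$. If $W$ vanishes on $(t_1,t_2)\times\mathcal N$ for a neighbourhood $\mathcal N$ of $\partial B$ in $B$, then $W=0$ in the cylinder.

\begin{lemma}\label{LEM:mom}
Let $U\in\Omega$.

(i) Every moment of $f(U)$ is a polynomial in $s$.

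(ii) If all the moments of $f(U)$ vanish, then $U=0$. If all of them are independent of $s$, then $U$ is independent of $t$.
\end{lemma}

\begin{proof}
(i) Take $\zeta=x_1+ix_2$. For $z\in\mathbb C$, the formula
\[
N(z)\cdot X=t-x_3-z\zeta-\bar z\bar\zeta+|z|^2(t+x_3)
\]
defines a null vector. Apply $\partial_z^k$ at $z=0$ to the second identity in $(\mathbf{P}_1)$, as (\ref{sublin}) allows. We get $\int g^{(k+1)}(s)M_k[f(U)](s,\omega)\,ds=0$ for all $g$.

(ii) Let $W=U$ in the first case, and let $W$ be the difference of $U$ and any of its time translates in the second. Then $H:=\Box W$ has zero moments, its support satisfies (\ref{sublin}), $W=\Phi^-[H]$, and $H=VW$ with $V$ bounded.

The function $H$ is orthogonal to $g(t-x_3)(x_1+ix_2)^k$ and to all its rotations, for every $g\in C_c^\infty(\R)$. So it is orthogonal to the projection of this function on the spherical harmonics of degree $k$, which is a multiple of $(x_1+ix_2)^k\phi_g(t,|x|)$, where
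\[
\phi_g(t,r):=\int_{-1}^1g(t-r\sigma)(1-\sigma^2)^k\,d\sigma .
\]
Rotating again, we get $\int HP(x)\phi_g(t,|x|)\,dX=0$ for every homogeneous harmonic polynomial $P$ of degree $k$.

Now let $\theta\in C_c^\infty((-3R,3R)\times(R,2R))$ and $\psi:=\Phi^+[P(x)\theta(t,|x|)]$. Then $\psi$ is supported in $\{|t|\le5R+|x|\}$ and has the form $P(x)\phi(t,|x|)$, with $\phi_{tt}=\phi_{rr}+(2k+2)\phi_r/r$ for $r<R$. The function $\phi_g$ solves the same equation, and it agrees with $\phi$ at $r=0$ if $g$ is a suitable multiple of $\phi(\cdot,0)$. After a Fourier transform in $t$, the uniqueness of the regular solution of Bessel's equation gives $\phi=\phi_g$ for $r<R$.

If $R$ is large, (\ref{sublin}) shows that the supports of $H$ and $\psi$ only meet in $\{|x|<R\}$. Hence
\[
\int WP\theta\,dX=\int H\psi\,dX=0 .
\]
Thus $W=0$ for $|t|<3R$ and $R<|x|<2R$. By unique continuation, $W=0$ on $(-3R,3R)\times B_{2R}$, and we let $R\to\infty$.
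\end{proof}

The reason behind the next lemma is the following. If $K_U$ spreads like $|t|^\gamma$, the polynomial form of the moments forces its limit shapes as $t\to+\infty$ and $t\to-\infty$ to be related by the factor $e^{i\pi\gamma}$. For $0<\gamma<1$ this is impossible in $\R^3$.

\begin{lemma}\label{LEM:rigid}
Every $U\in\Omega$ is independent of $t$.
\end{lemma}

\begin{proof}
Let $\gamma\in[0,1]$ be the infimum of the $\gamma'\ge0$ such that $|x|\le C(1+|t|)^{\gamma'}$ on $K_U$, and write $M_k:=M_k[f(U)]$. On $K_U\cap\{t-\omega\cdot x=s\}$ we have $|t|\sim|s|$ and $|x|\le|s|^{\gamma+o(1)}$ as $|s|\to\infty$. By $(\mathbf{P}_2)$,
\[
\beta_k:=\deg M_k(\cdot,\omega)-\gamma k\le0,
\]
where $\deg0=-\infty$. If $\gamma=0$, Lemma \ref{LEM:mom} gives the result. We assume $\gamma>0$ and reach a contradiction in four steps.

\emph{Step 1: choice of $\omega$.} Take $X_n=(t_n,x_n)\in K_U$ with $|t_n|\to\infty$ and $|x_n|=|t_n|^{\gamma+o(1)}$, such that $U(X_n+\cdot)\to U^*\in\Omega$. Since $U^*\ne0$, Lemma \ref{LEM:mom} provides $l$ and $s^*$ such that $M_l[f(U^*)](s^*,\omega)\ne0$ for all $\omega$ in a nonempty open set.

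Take also $\sigma_n\to+\infty$. Along a subsequence, the points $x_n$, those of $Y(X_n)-x_n$ and those of $\sigma_n^{-\gamma}Y(\pm\sigma_n,0)$ either converge, or diverge with a limit direction. Let $\mathcal A^\pm$ be the set of the finite limits of $\sigma_n^{-\gamma}Y(\pm\sigma_n,0)$. We fix $\omega$ in the above open set, not parallel to any of the limit directions, and such that
\begin{equation}
\zeta(a^-)\ne e^{i\pi\gamma}\zeta(a^+)\qquad\textrm{whenever }a^\pm\in\mathcal A^\pm\textrm{ and }a^-\ne e^{i\pi\gamma}a^+\textrm{ in }\mathbb C^3. \label{generic}
\end{equation}
This excludes only finitely many $\omega$. Indeed, $\omega\mapsto[\mathbf e_1+i\mathbf e_2]$ is a bijection onto a smooth conic of the complex projective plane, which meets any line in at most two points.

\emph{Step 2: $\beta:=\limsup_k\beta_k$ is finite.} Put $s_n:=t_n-\omega\cdot x_n+s^*$, and let $\rho_n$ be the image under $\zeta$ of the measure $f(U(s_n+\omega\cdot x,x))\,dx$. By $(\mathbf{P}_2)$, the measures $\rho_n$ have bounded total variation. Along a subsequence, they are supported at bounded distance from $\zeta_0:=\zeta(x_n)$ and from points $\zeta_1,\dots,\zeta_m$, depending on $n$, such that $|\zeta_j|\le|t_n|^{\gamma+o(1)}$ and $d_j:=|\zeta_j-\zeta_0|\to\infty$. We order them so that $d_1\le\dots\le d_m$.

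Points of $K_U$ which diverge from $X_n$ cannot stay at bounded distance from the line $X_n+\R(1,\omega)$, by $(\mathbf{P}_3)$ and the choice of $\omega$. So the integral of $(\zeta-\zeta_0)^l$ over the part of $\rho_n$ near $\zeta_0$ tends to $M_l[f(U^*)](s^*,\omega)$.

Fix integers $n_j>l+n_1+\dots+n_{j-1}$ and consider the polynomial
\[
P_n(\zeta):=(\zeta-\zeta_0)^l\prod_{j=1}^m\Big(\frac{\zeta-\zeta_j}{\zeta_0-\zeta_j}\Big)^{n_j},
\]
whose degree we call $d$. For $j\ge1$, it is $O(1/d_j)$ at bounded distance from $\zeta_j$. For fixed $k$, the product $(\zeta/\zeta_0)^kP_n$ also tends to zero there. Indeed, either $|\zeta_j|\le2|\zeta_0|$, or $d_j\ge|t_n|^{\gamma+o(1)}$ while $|\zeta_j/\zeta_0|\le|t_n|^{o(1)}$. Therefore
\[
\int(\zeta/\zeta_0)^kP_n\,d\rho_n\to M_l[f(U^*)](s^*,\omega)\ne0 .
\]
The coefficient of $\zeta^h$ in $P_n$ has modulus at most $|t_n|^{\gamma(d-h)+o(1)}$, and $|s_n|\sim|t_n|$. So the modulus of the integral is at most $\sum_{h=0}^d|t_n|^{\gamma d+\beta_{k+h}+o(1)}$. It follows that $\max_{0\le h\le d}\beta_{k+h}\ge-\gamma d$ for every $k$.

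\emph{Step 3: $\gamma$ is rational.} Fix an integer $B$ with $\gamma B>1-\beta$. By $(\mathbf{P}_2)$, the set $\zeta(K_U\cap\{t-\omega\cdot x=\pm\sigma_n\})$ lies at bounded distance from at most $J$ of its points $\zeta_j^\pm$. Let $q_n^\pm(z)=\sum_hq_{n,h}^\pm z^h$ be the polynomial $\prod_j(z-\sigma_n^{-\gamma}\zeta_j^\pm)^B$, divided by the largest modulus of its coefficients. On that set $|q_n^\pm(\sigma_n^{-\gamma}\zeta)|\le\sigma_n^{-\gamma B+o(1)}$, so that, for every fixed $k$,
\begin{equation}
\Big|\sum_hq_{n,h}^\pm\,\sigma_n^{-\gamma(k+h)}M_{k+h}(\pm\sigma_n,\omega)\Big|\le\sigma_n^{-\gamma B+o(1)} . \label{rec}
\end{equation}
Along a subsequence $q_n^\pm\to q^\pm\ne0$, and the roots of $q^\pm$ are the finite limits of $\sigma_n^{-\gamma}\zeta_j^\pm$.

These roots belong to $\zeta(\mathcal A^\pm)$. In fact, a point $(t',x')$ of the hyperplane is within distance $2|x'|$ of $(\pm\sigma_n,0)$, so $(\mathbf{P}_3)$ gives $\dist(x',Y(\pm\sigma_n,0))\le2\eps|x'|+C_\eps$ if it lies in $K_U$. If $\sigma_n^{-\gamma}x'$ converges, its limit is therefore in $\mathcal A^\pm$. If it diverges, so does its image under $\zeta$, by the choice of $\omega$.

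Let $c_k$ be the leading coefficient of $M_k$, so that $\sigma_n^{-\gamma k}M_k(\sigma_n,\omega)\sim c_k\sigma_n^{\beta_k}$ when $M_k\ne0$. Fix $h_0$ with $q_{h_0}^+\ne0$, and a sequence of indices $k\to\infty$ along which $\beta_{k+h_0}\to\beta$. For each large $k$ in this sequence, the term $h_0$ in (\ref{rec}) is much larger than the right hand side. So there is $h\ne h_0$ with $\beta_{k+h}\ge\beta_{k+h_0}$. Along a subsequence $h$ is fixed, and $\beta_{k+h}-\beta_{k+h_0}\to0$ by the definition of $\beta$. This difference is congruent to $\gamma(h_0-h)$ modulo $1$, and hence $\gamma(h_0-h)$ is an integer.

\emph{Step 4: conclusion.} By Step 3, the finite $\beta_k$ lie in a discrete set. Hence $\beta_k\le\beta$ for large $k$, with equality infinitely often. Put $b_k:=c_k$ if $\beta_k=\beta$, and $b_k:=0$ otherwise. If $b_k\ne0$, then $(-1)^{\deg M_k}=e^{i\pi(\gamma k+\beta)}$. Dividing (\ref{rec}) by $\sigma_n^\beta$ and letting $n\to\infty$, we obtain
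\[
\sum_hq_h^+\,b_{k+h}=0\quad\textrm{and}\quad\sum_hq_h^-\,e^{i\pi\gamma h}\,b_{k+h}=0\qquad\textrm{for all large }k .
\]
So $(b_k)$ eventually satisfies the recurrence given by the greatest common divisor of $q^+(z)$ and $q^-(e^{i\pi\gamma}z)$. Since it is not eventually zero, these two polynomials have a common root $z\ne0$.

If $\gamma=1$, this is impossible, because all the roots of $q^\pm$ vanish by (\ref{sublin}). If $0<\gamma<1$, we find $a^\pm\in\mathcal A^\pm$ with $\zeta(a^-)=e^{i\pi\gamma}\zeta(a^+)\ne0$. Then (\ref{generic}) forces $a^-=e^{i\pi\gamma}a^+$, which cannot hold for real vectors with $a^+\ne0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{THM:main}]
Take $v$ from Lemma \ref{LEM:duh} and $\cV$ from Lemma \ref{LEM:vel}. Given $t_n\to+\infty$, Lemma \ref{LEM:strong} provides the decomposition along a subsequence, with nonzero limit profiles $U^j$. By Lemma \ref{LEM:vel} we may assume that $x_n^j/t_n\to\nu_j\in\cV$. By Lemma \ref{LEM:rigid}, $U^j$ is stationary in the frame moving with velocity $\nu_j$. This means that $U^j(t,x)=Q_j(x-\nu_jt)$ with $Q_j:=U^j(0)\in D^{1,2}(\R^3)$. Hence $Q_j$ is a soliton of velocity $\nu_j$ and $\vec U^j(0)=\vec Q_j$.
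\end{proof}

\end{document}
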